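\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
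\newcommand{\cY}{\mathcal Y}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\FEt}{\mathrm{FEt}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Motivic ambidexterity and Morava motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that motivic colimits and motivic limits agree after localization at a Morava $K$-theory, whenever they are indexed by a stack which is étale locally a $\pi$-finite space (e.g.\ an étale classifying space or a higher gerbe). This is a motivic form of the ambidexterity theorem of Hopkins and Lurie, and it holds over any base on which the prime is invertible. As applications, we compute the Morava motives of étale Eilenberg--Mac Lane stacks, prove that in characteristic zero all $\pi$-finite étale stacks have pure Morava motives, and embed the Galois cohomology group $H^{n+1}(k,\Q_p/\Z_p(n))$ into the Picard group of pure Morava motives of height $n$.
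\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Bachmann, Elmanto and Heller \cite{BEH} define the colimit of a diagram of motivic spectra indexed by a stack $f:\cX\to S$. It is the left adjoint $f_\sharp$ of the constant diagram functor $f^*$. When $f$ is finite étale, a norm map identifies $f_\sharp$ with the right adjoint $f_*$. They call this property \emph{$\FEt$-semiadditivity}, and it is the source of the transfers between their extended powers. In \cite[Remark 4.1]{BEH} they point out that the definition can be iterated by passing to diagonals, and they leave the resulting higher theory open.

The category $\SH$ itself does not have the next level of this property, since $\Sigma^\infty_+B_\et\mu_p$ is not dualizable. We prove that its localizations at Morava $K$-theories have all levels. Fix a prime $p$ and a height $n\ge1$, and let $K(n)$ be the motivic Morava $K$-theory. Call a stack over $S$ \emph{$\pi$-finite étale} if it is étale locally constant with $\pi$-finite fibers.

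\begin{theorem}[Theorem \ref{thm:sphere}]\label{thm:main}
Let $S$ be a qcqs scheme on which $p$ is invertible, and let $f:\cX\to S$ be $\pi$-finite étale. Then the norm map
\[ \Nm_f: f_\sharp\Rightarrow f_*: L_{K(n)}\SH(\cX)\to L_{K(n)}\SH(S) \]
is defined and is an equivalence. In particular $L_{K(n)}\Sigma^\infty_+\cX$ is dualizable, and is its own dual.
\end{theorem}

Three examples show what the theorem covers.

\begin{example}
Let $G$ be a finite group and $\cX=B_\et G$. Then $K(n)$-locally the geometric homotopy orbits and the geometric homotopy fixed points of $G$ agree. This cannot be checked on a cell structure, since the motive of $B_\et G$ need not be mixed Tate, even over $\CC$ \cite{Tot}.
\end{example}

\begin{example}\label{ex:gerbe}
Let $k$ be a field and $A$ a finite Galois module. A class $\alpha\in H^{m+1}(k,A)$ classifies a torsor $\cG_\alpha$ under $B^m_\et A$. The extensions of $k$ over which $\cG_\alpha$ has a point are exactly those which kill $\alpha$. So the universal splitting object of any Galois cohomology class is $K(n)$-locally dualizable.
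\end{example}

\begin{example}
Over a field, the norm residue theorem \cite{Voe11} identifies $B^m_\et\mu_{p^r}^{\otimes m}$ with the motivic Eilenberg--Mac Lane space $K(\Z/p^r(m),m)$. These spaces are therefore $K(n)$-locally self-dual.
\end{example}

\subsection{Why motivic ambidexterity?}
In topology, the $K(n)$-local vanishing of the Tate construction is due to Greenlees--Sadofsky and Hovey--Sadofsky \cite{GS,HSa}, and Strickland \cite{Str} studied the resulting duality for finite groupoids. Hopkins and Lurie \cite{HL} extended this to all $\pi$-finite spaces. Carmeli, Schlank and Yanovski \cite{CSY} found a second proof, based on power operations. The theorem provides integration over $\pi$-finite spaces, and with it a Fourier transform which turns cohomology classes of degree $n+1$ into invertible objects of height $n$ \cite{BCSY}; see also \cite{SW}.

Theorem \ref{thm:main} does not follow formally from these results. The category $L_{K(n)}\SH$ satisfies Nisnevich descent but not étale descent. The stacks in question are not Nisnevich locally constant, and they may have no points over the base. For the same reason the motivic statement carries arithmetic information: it allows one to integrate over Galois cohomology classes and to obtain algebraic cycles.

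Our proof uses the formalism of \cite{HL}; a general parametrized version of it is developed in \cite{CLL}. The idea of lowering $p$-adic valuations by iterated wreath products comes from \cite{CSY}. We need two further ingredients. Nonsplit $\mu_p$-gerbes are treated using Severi--Brauer varieties. Higher gerbes are covered by motivic extended powers formed \emph{relative to the gerbe}, and the rigidity of algebraic cobordism of fields lets us test these covers at geometric points.

\subsection{Motivic ambidexterity in practice}
Write $\cD_n(S)$ for the category of $(p,v_1,\dots,v_{n-1})$-complete modules over $\MGL_{(p)}[v_n^{-1}]$, and $[\cX]\in\cD_n(S)$ for the motive of $\cX$. The first application is a motivic version of the computation of Ravenel and Wilson \cite{RW}.

\begin{theorem}[Theorem \ref{thm:RW}]
Let $m,r\ge1$. Over a field of characteristic $\ne p$, the motive $[B^m_\et\mu_{p^r}^{\otimes m}]$ is a sum of $p^{r\binom nm}$ objects of the form $\Sigma^{2j,j}\one$.
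\end{theorem}

The ordinary motives of motivic Eilenberg--Mac Lane spaces were studied by Voevodsky \cite{Voe10}, and at the characteristic by Bachmann and Hopkins \cite{BHo}. Our proof uses neither these results nor the norm residue theorem.

From now on let $k$ be a field of characteristic zero.

\begin{theorem}[Theorem \ref{thm:pure}]
If $\cX$ is $\pi$-finite étale over $k$, then $[\cX]$ is a retract of a finite sum of objects $\Sigma^{2j,j}[Z]$ with $Z$ smooth and projective.
\end{theorem}

Thus $\cX$ has a Morava motive in the classical sense, cut out by an idempotent correspondence. Let $K_*=\overline\F_p[u^{\pm1}]$, equipped with a formal group law of height $n$. Let $\Mot_K(k)$ be the category of pure motives for the oriented theory $\Omega^*\otimes_LK_*$, where $\Omega^*$ is algebraic cobordism and $L$ is the Lazard ring. The motives of the stacks in Example \ref{ex:gerbe} give the following.

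\begin{theorem}[Theorem \ref{thm:pic}]
There is an injective homomorphism, natural in $k$,
\[ H^{n+1}(k,\Q_p/\Z_p(n))\longrightarrow\operatorname{Pic}\Mot_K(k). \]
\end{theorem}

For $n=1$ the source is the $p$-primary Brauer group, and the statement is familiar from the $K$-motives of central simple algebras. Sechin and Semenov \cite{SS} proposed that Morava motives of height $n$ detect cohomological invariants up to degree $n+1$, and analyzed the case of a symbol. For $p=2$, Lavrenov and Sechin \cite{LS} used quadrics to attach invertible Morava motives to the elements of $K^M_{n+1}(k)/2$. The theorem above treats all primes and classes of every order. We do not compare the two constructions.

Finally, say that a smooth projective variety $Z$ \emph{has a $v_n$-point} if some smooth projective variety mapping to $Z$ has nonzero class in $K(n)_*=\F_p[v_n^{\pm1}]$. If $\dim Z<p^n-1$, this means that $Z$ has a zero-cycle of degree prime to $p$. Rost's norm varieties detect the vanishing of a symbol by such zero-cycles. We obtain a substitute for classes which are not symbols.

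\begin{theorem}[Theorem \ref{thm:splitting}]
Let $\alpha\in H^{m+1}(k,\mu_p^{\otimes m})$ with $1\le m<n$. There is a smooth projective $k$-scheme $Z$ such that a field extension $F/k$ kills $\alpha$ if and only if $Z_F$ has a $v_n$-point.
\end{theorem}

\subsection{Organization}
In \S\ref{sec:def} we define higher $\FEt$-semiadditivity and express it as a duality statement. In \S\ref{sec:chromatic} we introduce the localized categories and prove the rigidity results. In \S\ref{sec:gerbes} we treat finite gerbes, and in \S\ref{sec:higher} we prove Theorem \ref{thm:main}. The applications occupy \S\ref{sec:motives} and \S\ref{sec:galois}. Appendix \ref{app} contains the nilpotence argument which takes us from $\MGL$-modules to spectra.

\subsection{Notation and conventions}
Put $S_0=\Spec\Z[1/p]$. Let $\Sch$ be the category of qcqs $S_0$-schemes, subject to a sufficiently large cardinality bound. Smooth morphisms are of finite presentation. A \emph{stack} is an étale sheaf of spaces on $\Sch$, and $\ul A$ is the constant stack on a space $A$. Quotients, truncations and classifying stacks are formed in the étale topology, and we drop the subscript from $B_\et$.

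A \emph{twist} of $M$ is an object $\Sigma^{2j,j}M$ with $j\in\Z$. We grade $L$ so that $L_j$ maps to $\pi_{2j,j}\MGL$. Let $v_i\in L$ be the coefficient of $x^{p^i}$ in the $p$-series $[p](x)$, and put $I_n=(v_0,\dots,v_{n-1})$. Completions and power series rings are taken in the graded sense.

\section{Higher $\FEt$-semiadditivity: definition and first properties}\label{sec:def}
In this section we work with an arbitrary \emph{coefficient system}. By this we mean a Nisnevich sheaf $\cC$ of stable presentably symmetric monoidal $\infty$-categories on $\Sch$ with the following property: for smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula. Morphisms of coefficient systems are symmetric monoidal, preserve colimits, and commute with the functors $f_\sharp$. We extend $\cC$ to Nisnevich sheaves by $\cC(\cX)=\lim_{T\to\cX}\cC(T)$.

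\subsection{Motivic colimits along $\pi$-finite étale morphisms}

\begin{definition}
Let $m\ge-2$. A space is \emph{$m$-finite} if it is $m$-truncated and has finitely many components and finite homotopy groups. A morphism of stacks $f:\cX\to\cY$ is \emph{$m$-finite étale} if, for every scheme $T\to\cY$, the stack $\cX_T$ is étale locally on $T$ of the form $\ul A\times T$ with $A$ an $m$-finite space. The spaces $A$ which occur are the \emph{fibers} of $f$. We say \emph{$\pi$-finite} for ``$m$-finite for some $m$''.
\end{definition}

For $m=-1$ and $m=0$ we recover clopen immersions and finite étale morphisms.

We will use some standard facts about locally constant sheaves. A $\pi$-finite space has a model with finite skeleta, so the stack of maps $\ul A\to\ul{A'}$ is $\ul{\Map(A,A')}$. Hence morphisms between $\pi$-finite étale stacks are locally constant, and forms of $A$ are classified by $\ul{B\mathrm{Aut}(A)}$. It follows that $\pi$-finite étale morphisms are closed under composition, finite limits, relative truncation and quotients by finite groups, and that these operations are computed on fibers. By continuity of étale cohomology, a $\pi$-finite étale stack over a scheme commutes with filtered colimits of rings, and is pulled back from a scheme of finite type over $S_0$. Its sections over a henselian local ring agree with its sections over the residue field.

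\begin{lemma}\label{lem:sharp}
Let $f:\cX\to\cY$ be $\pi$-finite étale.
\begin{enumerate}
\item If $\cY=T$ is a scheme, then $\cX$ lies in the subcategory of Nisnevich sheaves over $T$ generated under colimits by smooth $T$-schemes.
\item The functor $f^*$ has a left adjoint $f_\sharp$. It satisfies base change and the projection formula, and commutes with morphisms of coefficient systems.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f$ be $m$-finite étale. We use induction on $m$, the case $m\le0$ being clear. Consider the family of all $T$-morphisms $U_i\to\cX$ with $U_i$ smooth over $T$. It is a Nisnevich cover. Indeed, any section of $\cX$ comes locally from a finitely presented closed subscheme $T'$ of a smooth $T$-scheme $U$. The henselizations of $T'$ and of $U$ at a point $t\in T'$ have the same residue field. So near $t$ the section extends to a Nisnevich neighborhood of $t$ in $U$.

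Hence $\cX$ is the colimit of the Čech nerve of this family. Its terms are coproducts of stacks $U_{i_0}\times_\cX\dots\times_\cX U_{i_s}$. Each of these is $(m-1)$-finite étale over the smooth $T$-scheme $U_{i_0}\times_T\dots\times_TU_{i_s}$, and we conclude by induction.

(2) Suppose that $\cX=\colim\cX_i$ over $T$ and that the claim holds for each $f_i:\cX_i\to T$. Then $f_\sharp M=\colim f_{i\sharp}(M|_{\cX_i})$, and this has the stated properties because colimits of sheaves are universal. By (1) the claim holds over schemes. For general $\cY$ pass to the limit over all $T\to\cY$, as in the proof of \cite[Lemma 4.6]{BEH}.
\end{proof}

By part (1), over a scheme $f_\sharp$ is the motivic colimit functor of \cite[Proposition 4.7]{BEH}. We write $[\cX]=f_\sharp\one\in\cC(\cY)$, and $\epsilon:[\cX]\to\one$ for the counit. Base change and the projection formula give $[\cX\times_\cY\cX']\simeq[\cX]\otimes[\cX']$.

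\subsection{The trace form}
The next definition iterates \cite[Definition 4.2]{BEH}, following \cite[\S4.1]{HL}.

\begin{definition}
Every $\cC$ is $(-2)$-$\FEt$-semiadditive. Suppose that $\cC$ is $(m-1)$-$\FEt$-semiadditive, so that we have adjunctions $g^*\dashv g_\sharp$ for all $(m-1)$-finite étale $g$. Let $f:\cX\to\cY$ be $m$-finite étale, with diagonal $\Delta$ and projections $f_1,f_2:\cX\times_\cY\cX\to\cX$. The unit for $\Delta$ gives a transformation
\[ \nu_f:f^*f_\sharp\simeq f_{2\sharp}f_1^*\Rightarrow f_{2\sharp}\Delta_\sharp\Delta^*f_1^*\simeq\id, \]
whose adjoint is the \emph{norm} $\Nm_f:f_\sharp\Rightarrow f_*$. We call $f$ \emph{ambidextrous} if $\Nm_f$ is an equivalence. We call $\cC$ \emph{$m$-$\FEt$-semiadditive} if every such $f$ is ambidextrous.
\end{definition}

In this situation the \emph{trace form} of $f$ is the pairing
\[ [\cX]\otimes[\cX]\simeq f_\sharp f^*f_\sharp\one\xrightarrow{\nu_f}f_\sharp\one\xrightarrow{\epsilon}\one. \]
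The following criterion is a version of \cite[Proposition 5.1.8]{HL}.

\begin{lemma}\label{lem:trace}
Let $\cC$ be $(m-1)$-$\FEt$-semiadditive and let $f$ be $m$-finite étale. Then $f$ is ambidextrous if and only if its trace form is a perfect pairing. In that case the unit of $f^*\dashv f_\sharp$ is $\tr_f\otimes(-)$, where $\tr_f:\one\to[\cX]$ is the unique map with $\nu_f\circ f^*\tr_f\simeq\id$.
\end{lemma}
\begin{proof}
By induction, the unit for $\Delta$ is $\tr_\Delta\otimes(-)$, and $\tr_\Delta$ is preserved by base change. In particular $\nu_f$ is $\cC(\cY)$-linear, and $\tr_\Delta$ is invariant under exchanging the factors of $\cX\times_\cY\cX$. The map
\[ \Map(M,[\cX]\otimes N)\to\Map([\cX]\otimes M,N)\simeq\Map(f^*M,f^*N) \]
induced by the trace form is therefore $a\mapsto\nu_f\circ f^*a$. It is an equivalence if $f$ is ambidextrous.

Conversely, suppose that it is an equivalence. Taking $M=N=\one$ gives $\tr_f$. The triangle identity on $f^*$ holds by linearity. For the other one, let $N\in\cC(\cX)$. The objects $f_\sharp f^*f_\sharp N$ and $f_\sharp(N\otimes f^*[\cX])$ are both identified with $(ff_1)_\sharp f_1^*N$. Under these identifications, $f_\sharp\nu_f(N)$ and $f_\sharp(N\otimes\nu_f(\one))$ are both the map induced by $\tr_\Delta$. So the composite $f_\sharp N\to f_\sharp f^*f_\sharp N\to f_\sharp N$ is $f_\sharp(N\otimes(\nu_f\circ f^*\tr_f))\simeq\id$.
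\end{proof}

\begin{corollary}\label{cor:local}
Ambidexterity is preserved by base change and by morphisms of coefficient systems. It can be checked after base change to all schemes $T\to\cY$, and Nisnevich locally on $T$.
\end{corollary}
\begin{proof}
Trace forms are compatible with these operations, by induction and the characterization of $\tr_\Delta$. Symmetric monoidal functors preserve perfect pairings. A pairing in a limit of symmetric monoidal categories is perfect if all of its components are.
\end{proof}

So in proving that a morphism is ambidextrous, we may always assume that its target is a scheme of finite type over $S_0$, and we may localize on it in the Nisnevich topology.

\subsection{Split morphisms}
Call a $\pi$-finite étale morphism $g$ \emph{split} if $\epsilon:g_\sharp\one\to\one$ has a section. Split morphisms are stable under composition and base change. The next lemma is the cancellation argument of \cite[\S2.4]{CSY}.

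\begin{lemma}\label{lem:cancel}
Let $\cC$ be $(m-1)$-$\FEt$-semiadditive. Let $g:\cX'\to\cX$ and $f:\cX\to\cY$ be $m$-finite étale, with $g$ ambidextrous. If $f$ is ambidextrous, so is $fg$. If $fg$ is ambidextrous and $g$ is split, then $f$ is ambidextrous.
\end{lemma}
\begin{proof}
Apply \cite[\S4.2]{HL} to the category of $\pi$-finite étale $\cY$-stacks. It shows that $\Nm_{fg}$ is the composite
\[ f_\sharp g_\sharp\xrightarrow{\Nm_f}f_*g_\sharp\xrightarrow{\Nm_g}f_*g_*. \]
This gives the first claim. For the second, $\Nm_f$ is an equivalence on all objects $g_\sharp g^*M\simeq g_\sharp\one\otimes M$, and $M$ is a retract of this object.
\end{proof}

\begin{remark}\label{rem:spans}
Suppose that all $\pi$-finite étale morphisms are ambidextrous. A morphism $g:\cX'\to\cX$ of $\pi$-finite étale $\cY$-stacks then has a transfer $g^!:[\cX]\to[\cX']$. Transfers are compatible with base change and composition, so spans act on the objects $[\cX]$ up to homotopy. The trace form is the span $\cX\times_\cY\cX\leftarrow\cX\to\cY$, and the reversed span is its coevaluation. Composing spans gives two consequences, as in \cite[\S3.3]{CSY}.
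\begin{enumerate}
\item Under the trace forms, $g^!$ is the transpose of $[\cX']\to[\cX]$.
\item The \emph{cardinality} $|\cX|=\epsilon\circ\tr_f$ is multiplicative for products over $\cY$. The dimension of the dualizable object $[\cX]$ is the cardinality of the free loop stack $\cX\times_{\cX\times_\cY\cX}\cX$.
\end{enumerate}
\end{remark}

\section{Chromatic localization}\label{sec:chromatic}
In this section we introduce the coefficient systems of interest, and give a numerical criterion for a morphism to be split.

\subsection{The categories}
Put $E=\MGL_{(p)}[v_n^{-1}]$ and $I=I_n$. For an $E$-module $M$, let $M/I$ be the iterated cofiber of $v_0,\dots,v_{n-1}$ on $M$. The ideal $I$ acts nilpotently on $M/I$. Let $\cD(T)=\cD_n(T)$ be the category of $I$-complete $E$-modules in $\SH(T)$. Let $\SH_n(T)$ be the Bousfield localization of $\SH(T)$ at $E/I$.

Pullbacks and smooth $f_\sharp$ preserve the equivalences inverted by these localizations. Hence pushforwards and étale pullbacks preserve local objects, and locality can be checked Nisnevich locally. So $\cD$ and $\SH_n$ are coefficient systems, and likewise $L_{K(n)}\SH$. The spectrum $K(n)$ is obtained from $E/I$ by killing the remaining generators of $L$, so there are morphisms
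\[ \SH\to\SH_n\to L_{K(n)}\SH\qquad\text{and}\qquad\SH_n\to\cD. \]
All of these systems are $0$-$\FEt$-semiadditive, because $\SH$ is \cite[Example 4.5]{BEH}.

The two images of $I$ in $\pi_{2*,*}(E\wedge E)$ generate the same ideal. So an $E$-module $M$ is $E/I$-acyclic if and only if $M/I=0$. It follows that $\cD(T)$ is the category of modules over the image of $E$ in $\SH_n(T)$. The functor $\SH_n(T)\to\cD(T)$ is conservative by definition.

\begin{lemma}\label{lem:dual}
Let $X,Z\in\cC(T)$, where $Z$ is dualizable and $Z\otimes(-)$ is conservative. If the map
\[ \gamma_Z:\hom(X,Z)\otimes Y\to\hom(X,Z\otimes Y) \]
is an equivalence for all $Y$, then $X$ is dualizable. In particular, $X\in\cD(T)$ is dualizable if $X/I$ is.
\end{lemma}
\begin{proof}
We have $\gamma_Z\simeq Z\otimes\gamma_\one$. For the last claim take $Z=(\one/I)^\vee$, which is a shifted twist of $\one/I$.
\end{proof}

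\subsection{Rigidity}
Let $\Lambda=\Lambda_n$ be the $I$-adic completion of $L_{(p)}[v_n^{-1}]$. It has no $p$-torsion, and $\Lambda/I$ is a domain.

For an $\MGL$-module $M$ write $\Gamma(T,M)$ for the graded spectrum of maps $\Sigma^{2*,*}\one\to M$ over $T$. Completion at $I$ preserves connectivity of such graded spectra. A complete one is connective if its reduction modulo $I$ is.

\begin{lemma}\label{lem:rigid}
\leavevmode
\begin{enumerate}
\item Let $R$ be a field of characteristic $\ne p$, or $\Z_{(\ell)}$ with $\ell\ne p$. Then $\pi_{2*,*}\one\cong\Lambda$ in $\cD(R)$.
\item An element of $\pi_{2*,*}\one$ in $\cD(S_0)$ takes the same value in $\Lambda$ at all field-valued points.
\item Let $\cY$ be $\pi$-finite étale over a noetherian scheme of finite dimension. A map between finite sums of twists of $\one$ in $\cD(\cY)$ is an equivalence if it is so at every geometric point.
\end{enumerate}
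\end{lemma}
\begin{proof}
(1) The graded spectrum $\Gamma(R,\MGL_{(p)})$ is connective with $\pi_0=L_{(p)}$, by \cite[\S8]{Hoy} and \cite{Spi}. Now invert $v_n$ and complete at the regular sequence $v_0,\dots,v_{n-1}$.

(2) Apply (1) to $\F_\ell\leftarrow\Z_{(\ell)}\to\Q$ and to field extensions.

(3) It suffices to check after pullback to noetherian schemes of finite dimension, since every map from an affine scheme to $\cY$ factors through one. Over such a scheme the cofiber vanishes modulo $I$ if it does so over every residue field \cite[Proposition B.3]{BHn}. By (1), the matrix of the map over a field is the same as over its algebraic closure.
\end{proof}

Let $\widehat\MU$ be the $I$-completion of $\MU_{(p)}[v_n^{-1}]$. It is $K(n)$-local, with homotopy ring $\Lambda$. Betti realization gives a symmetric monoidal functor $\rho$ from $\cD(\CC)$ to complete $\widehat\MU$-modules, which is the identity on $\Lambda$. On presheaves on smooth $\CC$-schemes, Betti realization inverts étale local equivalences \cite{DI}. So for $\pi$-finite $A$ there is a natural equivalence
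\begin{equation}\label{eq:betti}
\rho[\ul A]\simeq(\widehat\MU\wedge A_+)^\wedge_I.
\end{equation}

The $K(n)$-local spectrum $L_{K(n)}\Sigma^\infty_+A$ is dualizable \cite{HL}. Its base change to Lubin--Tate theory $\mathbf E$ is therefore a perfect module \cite[\S8]{HSt}. The class of this module in $K_0(\mathbf E)=\Z$ is
\[ \chi(A)=\dim_{K(n)_*}K(n)_{\mathrm{even}}A-\dim_{K(n)_*}K(n)_{\mathrm{odd}}A. \]

\begin{proposition}\label{prop:split}
Suppose that $\cD$ is $m$-$\FEt$-semiadditive. Let $g:\cX\to\cY$ be $m$-finite étale, with $\cY$ as in Lemma \ref{lem:rigid}(3). If $\chi(A)$ is prime to $p$ for every fiber $A$ of $g$, then $g$ is split in $\cD$.
\end{proposition}
\begin{proof}
The object $[\cX]$ is dualizable. The coevaluation, the diagonal and the evaluation give the Becker--Gottlieb transfer
\[ \one\to[\cX]\otimes[\cX]^\vee\to[\cX]\otimes[\cX]\otimes[\cX]^\vee\to[\cX]. \]
Its composite with $\epsilon$ is $\dim[\cX]$. We show that this is invertible, which by Lemma \ref{lem:rigid}(3) can be done at a geometric point. There $\cX$ is some $\ul A$, and $[\ul A]$ is pulled back from a dualizable object over $S_0$. By Lemma \ref{lem:rigid}(2) and \eqref{eq:betti}, its dimension is the image in $\Lambda$ of the dimension of $L_{K(n)}\Sigma^\infty_+A$. The latter maps to the unit $\chi(A)\in\pi_0\mathbf E$. It is therefore a unit, since base change to $\mathbf E$ is conservative on $K(n)$-local spectra.
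\end{proof}

\section{Finite gerbes}\label{sec:gerbes}
In this section we show that $\cD$ is $1$-$\FEt$-semiadditive. A vector bundle on a stack has Chern classes and a Thom class, pulled back from the universal case. The Thom isomorphism and the projective bundle formula hold over stacks, because they can be checked on schemes.

\subsection{The split case}
Let $x$ be the first Chern class of the tautological line bundle on $B\mu_{p^r}$.

\begin{lemma}\label{lem:Bmu}
The classes $x^i$, for $0\le i<p^{rn}$, define an equivalence $[B\mu_{p^r}]\simeq\bigoplus_i\Sigma^{2i,i}\one$ in $\cD(S_0)$.
\end{lemma}
\begin{proof}
It suffices to check this after mapping into each $M\in\cD(S_0)$ on which $I$ acts nilpotently. The stack $B\mu_{p^r}$ is the complement of the zero section in the $p^r$-th power of the tautological bundle on $B\mathbb G_m$. So we have a Gysin sequence
\[ \dots\to M^{**}[[x]]\xrightarrow{[p^r](x)}M^{**}[[x]]\to M^{**}(B\mu_{p^r})\to\cdots. \]
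Modulo $I$, the series $[p^r](x)$ is a unit times $x^{p^{rn}}$. Filtering $M^{**}$ by powers of $I$, we find that multiplication by $[p^r](x)$ is injective, with cokernel $\bigoplus_{i<p^{rn}}M^{**}x^i$.
\end{proof}

The next calculation is the same as in topology; compare \cite{Str}.

\begin{proposition}\label{prop:Bmu}
The morphism $B\mu_p\to S_0$ is ambidextrous for $\cD$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:Bmu} and \ref{lem:rigid}(3), it suffices to show that the trace form is perfect over an algebraically closed field. The trace form is the transfer of $1$ along the diagonal, an element of $\Lambda[[x,y]]/([p](x),[p](y))$. The diagonal is the pullback of the base point $*\to B\mu_p$ along the difference map. So the trace form is $\theta(x-_Fy)$, where $\theta\in\Lambda[[x]]/([p](x))$ is the transfer of $1$ from the base point and $F$ is the formal group law.

The projection formula gives $x\theta=0$. Hence $\theta=a\cdot[p](x)/x$ for some $a\in\Lambda$. The restriction of $\theta$ to the base point is the cardinality of $\mu_p$, namely $p$. So $a=1$.

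Now reduce modulo $I$ and put $q=p^n$. The ring becomes $(\Lambda/I)[x,y]/(x^q,y^q)$, and the trace form becomes $w(x,y)(x-y)^{q-1}$ for a unit $w$. Since $(x-y)^q=0$, this equals
\[ w(x,x)\sum_{i+j=q-1}x^iy^j, \]
which is a perfect pairing. As $\Lambda$ is $I$-complete, the result follows.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{prop:gerbe}
Every $\mu_p$-gerbe $f:\cG\to\cY$ is ambidextrous for $\cD$.
\end{proposition}
\begin{proof}
We may assume that $\cY=T$ is a scheme, and work Nisnevich locally. Then $\cG$ has a section over a finite étale cover of $T$. Push forward the structure sheaf along this section and take the part of weight one. This gives a vector bundle $V$ on $\cG$, of constant positive rank, on which the inertia $\mu_p$ acts by scalar multiplication. The bundle $\mathrm{Sym}^pV$ descends to $T$, so we may assume that it is trivial.

We claim that the top Chern class $c$ of $V$ acts nilpotently on $\one/I\in\cD(\cG)$. By the projective bundle formula we may pull back to $\PP(V)$. There $V$ has a line subbundle $\mathcal L$, and $c$ is a multiple of $x=c_1(\mathcal L)$. The line bundle $\mathcal L^{\otimes p}$ is a subbundle of the trivial bundle $\mathrm{Sym}^pV$, so its first Chern class $[p](x)$ is nilpotent. Modulo $I$, this class is a unit times $x^{p^n}$. Hence a power of $x$ lies in the ideal generated by $I$, which proves the claim.

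Choose $N\ge1$ such that $c^N$ acts as zero on $\one/I$, and put $U=V^{\oplus N}\setminus0$. The Gysin sequence over $\cG$ splits modulo $I$. Applying $f_\sharp$, we see that $[\cG]/I$ is a retract of $[U]/I$ in $\cD(T)$. The inertia acts freely on $U$. In fact $U$ is a torsor under $\mathbb G_m/\mu_p\cong\mathbb G_m$ over the Severi--Brauer $T$-scheme attached to $V^{\oplus N}$. So $U$ is a smooth $T$-scheme, and $[U]$ is dualizable by Atiyah duality. By Lemma \ref{lem:dual}, $[\cG]$ is dualizable.

Let $C$ be the reduction modulo $I$ of the cofiber of the map $[\cG]\to[\cG]^\vee$ given by the trace form. It is dualizable, and it lies in the thick tensor ideal generated by $[U]$. Over $U$ the gerbe has a section. So the pullback of $C$ to $U$ vanishes by Proposition \ref{prop:Bmu}, and hence $C\otimes[U]=0$. It follows that $C\otimes C=0$. As $C$ is a retract of $C\otimes C^\vee\otimes C$, it is zero.
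\end{proof}

\begin{corollary}\label{cor:one}
The system $\cD$ is $1$-$\FEt$-semiadditive.
\end{corollary}
\begin{proof}
Let $\cX\to T$ be $1$-finite étale, with $T$ of finite type over $S_0$. Factoring through the sheaf of components, we may assume that the fibers are connected. Nisnevich locally, $\cX$ has a section over a finite étale cover $T'\to T$, and $T'\to\cX$ is finite étale of constant degree $d>0$. The associated $\Sigma_d$-torsor $W\to\cX$ is finite étale over $T'$. Thus $\cX\simeq W/\Sigma_d$ with $W$ finite étale over $T$.

Let $P\subset\Sigma_d$ be a Sylow $p$-subgroup and let $T_1=\mathrm{Isom}_T(\Z/p,\mu_p)$. Put $\cX'=(W/P)\times_TT_1$. Then $\cX'\to\cX$ is finite étale of degree prime to $p$, so it is split by Proposition \ref{prop:split}. In the factorization
\[ \cX'\to BP\times T_1\to T_1\to T \]
the outer maps are finite étale. A central series of $P$ writes the middle map as a composite of $\mu_p$-gerbes. We conclude by Proposition \ref{prop:gerbe} and Lemma \ref{lem:cancel}.
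\end{proof}

\section{Extended powers and higher gerbes}\label{sec:higher}
In this section we prove Theorem \ref{thm:main}. We cover an $m$-gerbe by an $(m-1)$-finite stack, in such a way that Proposition \ref{prop:split} applies to the cover.

\subsection{The covers}
For a space $A$ put $A\wr C_p=(A^p)_{hC_p}$. The following formula is well known.

\begin{lemma}\label{lem:wreath}
If $A$ is $\pi$-finite and $\chi=\chi(A)$, then $\chi(A\wr C_p)=(\chi^p-\chi)/p+p^n\chi$. In particular, if $\chi$ is nonzero with $p$-adic valuation $v\ge1$, then $\chi(A\wr C_p)$ has valuation $v-1$.
\end{lemma}
\begin{proof}
For a perfect $\mathbf E$-module $X$ let $DX=L_{K(n)}(X^{\otimes p})_{hC_p}$. A cofiber sequence $X'\to X\to X''$ gives a finite filtration of $DX$. Its graded pieces are $DX'$, $DX''$, and $\frac1p\binom pi$ copies of $X'^{\otimes i}\otimes X''^{\otimes(p-i)}$ for each $0<i<p$. Also $D\mathbf E$ is free of rank $p^n$. It follows that $DX$ is always perfect, and that $\chi(DX)-\chi(X)^p/p$ is additive in $X$. Since $K_0(\mathbf E)=\Z$, it equals $(p^n-1/p)\chi(X)$.
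\end{proof}

\begin{proposition}\label{prop:cover}
Let $m\ge2$, and let $f:\cX\to\cY$ be $m$-finite étale with all fibers equivalent to $K(C,m)$, for a finite abelian group $C$. Suppose that some finite étale morphism $\cY'\to\cY$ of constant degree $d>0$ lifts to $\cX$. Then there is a morphism $g:\cX'\to\cX$ such that $g$ and $fg$ are $(m-1)$-finite étale, and $\chi(A)$ is prime to $p$ for every fiber $A$ of $g$.
\end{proposition}
\begin{proof}
Put $\cX_0=\cY'$, regarded as a stack over $\cX$, and define
\[ \cX_{j+1}=(\cX_j\times_\cX\dots\times_\cX\cX_j)/C_p, \]
with $p$ factors permuted cyclically. This is the motivic extended power of an étale sheaf, as described in \cite[\S5.4]{BEH}, formed relative to $\cX$.

The fiber $A_0$ of $\cX_0\to\cX$ is a disjoint union of $d$ copies of $K(C,m-1)$. The fiber of $\cX_{j+1}\to\cX$ is $A_{j+1}=A_j\wr C_p$. All these spaces are $(m-1)$-finite, because $m\ge2$.

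Each $\cX_j$ is also $(m-1)$-finite étale over $\cY$. This is clear for $j=0$. If it holds for $j$, then it holds for the $p$-fold fiber product, which is $(m-1)$-finite étale over $\cX_j$. It then holds for the quotient by $C_p$, again because $m\ge2$.

The Morava $K$-theory of $K(C,m-1)$ is nonzero and even \cite{RW}, \cite[\S2]{HL}. So $\chi(A_0)>0$. Let $v$ be its $p$-adic valuation. By Lemma \ref{lem:wreath}, we can take $\cX'=\cX_v$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:modules}
The system $\cD$ is $m$-$\FEt$-semiadditive for every $m$.
\end{theorem}
\begin{proof}
We use induction, starting from Corollary \ref{cor:one}. Let $m\ge2$. An $m$-finite étale morphism factors through its relative $(m-1)$-truncation. By Lemma \ref{lem:cancel}, it therefore suffices to treat morphisms $f:\cX\to\cY$ with fibers of the form $K(C,m)$.

By Corollary \ref{cor:local} we may assume that $\cY$ is a scheme of finite type over $S_0$. Étale locally $f$ has sections, so Nisnevich locally it satisfies the hypotheses of Proposition \ref{prop:cover}. Let $g$ be the resulting cover. Both $g$ and $fg$ are ambidextrous by induction, and $g$ is split by Proposition \ref{prop:split}. So $f$ is ambidextrous by Lemma \ref{lem:cancel}.
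\end{proof}

\begin{theorem}\label{thm:sphere}
The system $\SH_n$ is $m$-$\FEt$-semiadditive for every $m$. Hence so is every coefficient system which receives a morphism from it, and in particular $L_{K(n)}\SH$.
\end{theorem}
\begin{proof}
Assume the claim for $m-1$. Let $\cX\to T$ be $m$-finite étale and put $X=[\cX]\in\SH_n(T)$. By Theorem \ref{thm:modules}, the trace form becomes perfect in $\cD(T)$. In particular, the map $\gamma_W$ of Lemma \ref{lem:dual} is an equivalence whenever $W$ underlies an object of $\cD(T)$.

The objects $W$ with this property form a thick subcategory. It therefore contains the object $Z$ of Proposition \ref{prop:nilpotent}. By Lemma \ref{lem:dual}, $X$ is dualizable. The map $X\to X^\vee$ given by the trace form is now an equivalence, since $\SH_n(T)\to\cD(T)$ is conservative and symmetric monoidal. The last claim follows from Corollary \ref{cor:local}.
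\end{proof}

\section{Morava motives of $\pi$-finite stacks}\label{sec:motives}
In this section we draw two consequences of self-duality for the objects $[\cX]\in\cD$.

\subsection{Eilenberg--Mac Lane stacks}
Fix $m,r\ge1$ and put $\cB^m=B^m\mu_{p^r}^{\otimes m}$ over $S_0$. For $N\ge1$ let
\[ \phi:\cT=(B\mu_{p^r})^{mN}\to\cB^m \]
be the sum of $N$ cup products, each with $m$ factors.

We use the following results of Ravenel and Wilson \cite{RW}; see \cite[\S2]{HL} for a treatment which includes $p=2$. The algebra $K(n)_*K(\Z/p^r,m)$ is even, of dimension $p^{r\binom nm}$. It is generated by the image of $K(n)_*((B\Z/p^r)^m)$ under the cup product map.

Recall also that the $\MU[v_n^{-1}]/I$-homology of a space is a free module, from which its $K(n)$-homology is obtained by base change \cite{JW,Wur}. It follows from \eqref{eq:betti} that $\rho[\cB^m]$ is a free $\widehat\MU$-module on $p^{r\binom nm}$ even generators. It also follows that $\rho[\cT]\to\rho[\cB^m]$ is split surjective for large $N$. Fix such an $N$.

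\begin{theorem}\label{thm:RW}
The morphism $\phi$ is split in $\cD$. Hence $[\cB^m]\in\cD(S_0)$ is a retract of a finite sum of twists of $\one$. Over any field of characteristic $\ne p$ it is a sum of $p^{r\binom nm}$ twists of $\one$, and there is an isomorphism of Hopf algebras
\[ \pi_{2*,*}[\cB^m]\cong\pi_{2*}(\widehat\MU\wedge K(\Z/p^r,m)_+)^\wedge_I. \]
\end{theorem}
\begin{proof}
By Remark \ref{rem:spans}(1), $\rho(\phi^!)$ is the transpose of a split surjection. So it is split injective, and there is a map $c:\rho[\cT]\to\one$ with $c\circ\rho(\phi^!)=\epsilon$. By Lemma \ref{lem:Bmu}, $c$ is a polynomial in Chern classes with coefficients in $\Lambda$. It therefore lifts to an endomorphism $c$ of $\one\in\cD(\cT)$, defined over $S_0$. Let $w$ be the composite
\[ \one\xrightarrow{\tr_\phi}\phi_\sharp\one\xrightarrow{\phi_\sharp c}\phi_\sharp\one\xrightarrow{\epsilon}\one\qquad\text{in }\cD(\cB^m). \]
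Its adjoint $[\cB^m]\to\one$ is $c\circ\phi^!$. So the restriction of $w$ to the base point $S_0\to\cB^m$ has Betti realization $1$. Every geometric point of $\cB^m$ factors through the base point. By Lemma \ref{lem:rigid}, $w$ is invertible, and so $\phi$ is split.

Thus $[\cB^m]$ is a retract of $[\cT]$. The corresponding idempotent and the Hopf algebra structure are given by matrices over $S_0$. By Lemma \ref{lem:rigid}(2), these take the same values over every field as under Betti realization.
\end{proof}

\begin{corollary}\label{cor:ngerbe}
Let $k$ be a field of characteristic $\ne p$ and $C$ a finite abelian $p$-group. If $\cG\to\Spec k$ is $n$-finite étale with fiber $K(C,n)$, then $|\cG|=1$. In particular $\one$ is a retract of $[\cG]$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:rigid}(1) we may take $k$ algebraically closed. By multiplicativity we may take $C=\Z/p^r$. The free loop stack of $B^mC$ is $B^mC\times B^{m-1}C$. So Remark \ref{rem:spans}(2) and Theorem \ref{thm:RW} give $|B^mC|\cdot|B^{m-1}C|=p^{r\binom nm}$. Since $|C|=p^r$ and $\Lambda$ has no $p$-torsion, induction gives $|B^mC|=p^{r\binom{n-1}m}$.
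\end{proof}

\subsection{Purity}
For the rest of the paper, apart from the appendix, $k$ is a field of characteristic zero.

\begin{lemma}\label{lem:U}
Let $\cX$ be $\pi$-finite étale over $k$. There is a smooth quasi-projective $k$-scheme $U$ and a morphism $U\to\cX$ such that $[U]/I\to[\cX]/I$ has a section.
\end{lemma}
\begin{proof}
We first show that $\cX$ receives a split morphism from a $1$-finite étale $k$-stack. Let $\cX$ be $m$-finite with $m\ge2$, and use induction on $m$. Choose a split morphism $\cY\to\tau_{\le m-1}\cX$ with $\cY$ $1$-finite, and let $\cX_1\to\cY$ be the pullback of $\cX$. Over each component of $\cY$, choose a point of $\cX_1$ defined over a finite extension of $k$. This point is a finite étale cover of that component. Propositions \ref{prop:cover} and \ref{prop:split} now give a split morphism to $\cX_1$ from an $(m-1)$-finite étale $k$-stack, to which we apply the induction hypothesis again.

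So we may assume that $\cX$ is $1$-finite and connected. As in the proof of Corollary \ref{cor:one}, it is then the quotient of a finite étale $k$-scheme by a finite group. The geometric model of the classifying space \cite[\S4.2]{MV} gives $[\cX]\simeq\colim_j[U_j]$, for a sequence of smooth quasi-projective $k$-schemes $U_j$ over $\cX$. Since $\one/I$ is compact in $\cD(k)$ and $[\cX]$ is dualizable, $[\cX]/I$ is compact. So we can take $U=U_j$ for large $j$.
\end{proof}

Call an object of $\cD(k)$ \emph{pure} if it is a retract of a finite sum of twists of objects $[Z]$, with $Z$ smooth and projective. Call $M\in\cD(k)$ \emph{positive} if $\Gamma(U,M)$ is connective for every smooth quasi-projective $U$. By resolution of singularities and the Gysin sequence, it suffices to test this for projective $U$.

Positive objects are closed under colimits, extensions and twists. Pure objects are positive, by Atiyah duality and the vanishing of $\MGL^{a,b}(U)$ for $a>2b$ \cite{Hoy}.

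\begin{theorem}\label{thm:pure}
Let $\cX$ be $\pi$-finite étale over $k$. Then $\Gamma(\cX,M)$ is connective for every positive $M$, and $[\cX]$ is pure.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:U}, $\Gamma(\cX,M)/I$ is a retract of $\Gamma(U,M)/I$, so it is connective. As $\Gamma(\cX,M)$ is complete, the first claim follows. For smooth projective $Z$, self-duality gives $\Gamma(Z,[\cX])\simeq\Gamma(\cX,[Z]^\vee)$. Hence $[\cX]$ is itself positive.

Let $P\to[\cX]$ be the sum of all homotopy classes of maps from twists of objects $[Z]$, with $Z$ smooth projective. It is surjective on each $\pi_0\Gamma(Z,-)$, so its fiber is positive. By the first claim it has a section $s$.

Since $[\cX]/I$ is compact, $s/I$ factors through $P'/I$ for a finite subsum $P'\subset P$. The composite $[\cX]\xrightarrow{s}P\to P'\to[\cX]$ is then the identity modulo $I$, and so it is an equivalence.
\end{proof}

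\begin{construction}\label{cons:MK}
Let $K_*$ be a graded $\Lambda/I$-algebra. For smooth projective $Z$ and $Z'$, the graded module of maps $[Z]\to[Z']$ becomes $\Omega^*(Z\times Z')\otimes_L\Lambda/I$ after reduction modulo $I$, up to a shift of the grading. This follows from Atiyah duality, connectivity, and the isomorphism $\Omega^*\cong\MGL^{2*,*}$ \cite{Lev}. Extension of scalars therefore defines a symmetric monoidal functor from pure objects to $\Mot_K(k)$, natural in $k$. We write $M_K(\cX)$ for the image of $[\cX]$.
\end{construction}

\section{Galois cohomology}\label{sec:galois}
In this section we apply the theory to the torsors $\cG_\alpha$ of Example \ref{ex:gerbe}.

\subsection{Recollections on norm varieties}\label{subsec:norm}
We use norm varieties only to show that our constructions detect nonzero classes. Let $m\ge1$ and $0\ne\alpha\in H^{m+1}(k,\mu_p^{\otimes m})$. We need three facts.
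\begin{enumerate}
\item After enlarging $k$, we may assume that $\alpha$ is a nonzero symbol and that every finite extension of $k$ has $p$-power degree. To see this, write $\alpha$ as a sum of symbols \cite{Voe11} and kill these one at a time using norm varieties. The kernel of each step is generated by the symbol being killed \cite[Theorem 2.1]{MS}; see \cite{OVV} for $p=2$. Stop just before $\alpha$ vanishes.
\item In this situation there is a smooth projective, geometrically connected variety $X$ of dimension $p^m-1$, such that an extension $F/k$ kills $\alpha$ if and only if $X_F$ has a closed point of degree prime to $p$ \cite{SJ}.
\item The module $\MGL_{(p)}\wedge X_+$ has a summand $R$, the Rost motive, whose projector fixes $1\in\mathrm{CH}^0(X)_{(p)}$. Over $\bar k$, it is a sum of $p$ twists of the unit. The free $L_{(p)}$-module $\pi_{2*,*}R_{\bar k}$ has a basis containing an element $e$ of degree $p^m-1$, such that the image of $\pi_{2*,*}R$ is $L_{(p)}e+I_m\cdot\pi_{2*,*}R_{\bar k}$. See \cite{VY,Yag} and \cite[\S6]{SS}.
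\end{enumerate}

\begin{lemma}\label{lem:lift}
Let $X$ be as in (2). Let $\cY$ be a smooth quasi-projective $k$-scheme or a $\pi$-finite étale $k$-stack. Suppose that $\alpha$ vanishes over every field over which $\cY$ has a point. Then, for every height $h\ge1$, the map $\epsilon:[\cY]\to\one$ factors through $\epsilon:[X]\to\one$ in $\cD_h(k)$.
\end{lemma}
\begin{proof}
Let $Q$ be the colimit of the Čech nerve $[X^{\bullet+1}]$, and let $C$ be the cofiber of $Q\to\one$. Then $C\otimes[X]=0$. So $C$ vanishes over every field over which $X$ has a closed point of degree prime to $p$. By \cite[Proposition B.3]{BHn}, it vanishes on every smooth $k$-scheme which maps to $\cY$. Hence $C\otimes[\cY]=0$, and $\epsilon$ factors as $[\cY]\simeq[\cY]\otimes Q\to Q\to\one$.

The skeletal filtration shows that the fiber of $[X]\to Q$ is positive. So $[\cY]\to Q$ lifts to $[X]$, by the definition of positivity or by Theorem \ref{thm:pure}.
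\end{proof}

\subsection{Splitting varieties}

\begin{theorem}\label{thm:splitting}
Let $\alpha\in H^{m+1}(k,\mu_p^{\otimes m})$ with $1\le m<n$. There is a smooth projective $k$-scheme $Z$ such that, for every field extension $F/k$, we have $\alpha_F=0$ if and only if $Z_F$ has a $v_n$-point.
\end{theorem}
\begin{proof}
Choose $U\to\cG_\alpha$ as in Lemma \ref{lem:U}, and let $Z$ be a smooth projective compactification of $U$. Suppose that $\alpha_F=0$. Then $\cG_\alpha$ has an $F$-point, so over $F$ the identity of $\one/I$ factors as
\[ \one/I\to[\cG_\alpha]/I\to[U]/I\to[Z]/I\xrightarrow{\epsilon}\one/I. \]
Hence $\Omega_*(Z_F)\otimes_LK(n)_*\to K(n)_*$ is onto, which means that $Z_F$ has a $v_n$-point.

Conversely, suppose that $Z_F$ has a $v_n$-point and that $\alpha_F\ne0$. Enlarge $F$ as in \S\ref{subsec:norm}(1), and let $X$ be the norm variety. The class $\alpha$ vanishes at the generic points of $Z_F$, and hence at all its points by the injectivity theorem of Bloch and Ogus. By Lemma \ref{lem:lift}, $X$ has a $v_n$-point.

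By the generalized degree formula \cite{LM}, the $L$-module $\Omega_*(X)$ is generated in degrees between $0$ and $p^m-1<p^n-1$. Only the generators of degree zero can have nonzero image in $K(n)_*$. So $X$ has a closed point of degree prime to $p$, a contradiction.
\end{proof}

\subsection{Invertible motives}
Let $K_*=\overline\F_p[u^{\pm1}]$, with $u$ of degree one and a formal group law of height $n$. All twists of the unit of $\Mot_K(k)$ are isomorphic. For a finite abelian $p$-group $C$, put $C(n)=C\otimes\Z_p(n)$ and $C^\vee=\mathrm{Hom}(C,\Q_p/\Z_p)$.

By Theorem \ref{thm:RW}, the algebra $M_K(B^nC(n))$ is a sum of copies of the unit, and is given by the topological algebra $K_0K(C,n)$. Here we use a fixed generator of $\Z_p(1)$ over $\CC$. The formal group $\mathrm{Spf}\,K^0K(\Q_p/\Z_p,n)$ has dimension and height one \cite{RW}, \cite[\S2]{HL}. Choose an isomorphism with the multiplicative formal group. By the same references, it identifies $K_0K(C,n)$ with the algebra of functions on $C^\vee$. We obtain an isomorphism of algebras, natural in $C$ and in $k$,
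\begin{equation}\label{eq:fourier}
M_K(B^nC(n))\cong\prod_{\lambda\in C^\vee}\one.
\end{equation}
If $\cG$ is a torsor under $B^nC(n)$, then $M_K(\cG)$ is a module over this algebra. So it decomposes as $\bigoplus_{\lambda\in C^\vee}M_K(\cG)_\lambda$.

\begin{lemma}\label{lem:shear}
Let $\psi:C\to C'$ be a homomorphism, and let $g:\cG\to\cG'$ be a $\psi$-equivariant map of torsors. For each $\lambda\in C'^\vee$, the induced map $M_K(\cG)_{\lambda\psi}\to M_K(\cG')_\lambda$ is an isomorphism.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:ngerbe}, we may check this after tensoring with $M_K(\cG)$. Consider the equivalences
\[ \cG\times B^nC(n)\to\cG\times\cG\qquad\text{and}\qquad\cG\times B^nC'(n)\to\cG\times\cG' \]
given by $(x,b)\mapsto(x,x+b)$ and $(x,b')\mapsto(x,g(x)+b')$. They are equivariant for the actions on the second factors, and they identify $\id\times\psi$ with $\id\times g$. This reduces us to the case of trivial torsors, where the claim is the naturality of \eqref{eq:fourier}.
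\end{proof}

\begin{construction}
Let $\alpha\in H^{n+1}(k,\Q_p/\Z_p(n))$. Choose a finite subgroup $\iota:C\subset\Q_p/\Z_p$ and a $B^nC(n)$-torsor $\cG$ whose class maps to $\alpha$. Put $\mathbf L_\alpha=M_K(\cG)_\iota$. By Lemma \ref{lem:shear}, the isomorphism class of $\mathbf L_\alpha$ does not depend on these choices.
\end{construction}

\begin{theorem}\label{thm:pic}
The assignment $\alpha\mapsto\mathbf L_\alpha$ is an injective homomorphism
\[ H^{n+1}(k,\Q_p/\Z_p(n))\to\operatorname{Pic}\Mot_K(k), \]
natural in $k$.
\end{theorem}
\begin{proof}
Naturality is clear, and $\mathbf L_0\cong\one$ by \eqref{eq:fourier}. Applying Lemma \ref{lem:shear} to the sum map $\cG_\alpha\times\cG_\beta\to\cG_{\alpha+\beta}$ gives $\mathbf L_\alpha\otimes\mathbf L_\beta\cong\mathbf L_{\alpha+\beta}$. So we have a homomorphism to the Picard group.

Suppose that it is not injective. Then its kernel contains an element of order $p$, which comes from a nonzero class $\alpha\in H^{n+1}(k,\mu_p^{\otimes n})$. We may assume that we are in the situation of \S\ref{subsec:norm}, with $m=n$. Put $\cG=\cG_\alpha$. We will obtain a contradiction by using the purity of $\cG$ at both of the heights $n$ and $n+1$.

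\emph{Height $n$.} By Lemma \ref{lem:shear}, $M_K(\cG)\cong\bigoplus_{j\in\Z/p}\mathbf L_{j\alpha}$. So it is a sum of $p$ copies of the unit. For an extension $F/k$, consider the $\Lambda_n/I_n$-module
\[ H(F)=\pi_{2*,*}(E/I_n\wedge\cG_{F+}). \]
The module $H(\bar k)$ is free of rank $p$, by Theorem \ref{thm:RW}. By purity, $H(F)\otimes K_*$ is the graded module of maps $\one\to M_K(\cG_F)$. So $H(k)\to H(\bar k)$ becomes surjective after tensoring with $K_*$. By Nakayama's lemma, its cokernel is a torsion module. Let $z\in H(\bar k)$ be the class of a $\bar k$-point of $\cG$. There is thus a nonzero homogeneous $a\in\Lambda_n/I_n$ such that $az$ comes from $H(k)$.

\emph{Height $n+1$.} Let $\widehat R$ be the image of the Rost motive in $\cD_{n+1}(k)$. Lemma \ref{lem:lift} gives a map $[\cG]\to[X]$ in $\cD_{n+1}(k)$ compatible with $\epsilon$. The composite of the projector of $R$ with $\epsilon$ is an element of $\Omega^0(X)_{(p)}$. It is a unit, since it lifts $1\in\mathrm{CH}^0(X)_{(p)}$. Cap with its inverse and then project to $\widehat R$. This gives an $\MGL$-linear map
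\[ b:\MGL\wedge\cG_+\to\widehat R\qquad\text{with }\epsilon b=\epsilon. \]

\emph{Comparison.} The ring $O=\Lambda_{n+1}/I_n$ is a graded power series ring in $v_n$ over a domain. So it is a domain, and $O[v_n^{-1}]$ contains $\Lambda_n/I_n$. Let $J$ be the free $O$-module $\pi_{2*,*}(\widehat R_{\bar k}/I_n)$. Let $\xi\in J$ be the image under $b$ of the chosen $\bar k$-point. Then $\epsilon(\xi)=1$.

By \S\ref{subsec:norm}(3) and completeness of $J/Oe$, the image of $\pi_{2*,*}\widehat R$ in $J$ lies in $Oe$. The same is true of $\pi_{2*,*}(\widehat R/I_n)$, which is a quotient of $\pi_{2*,*}\widehat R$ because $\widehat R$ is positive.

Now reduce $b$ modulo $I_n$, invert $v_n$, and apply the resulting map to a lift of $az$ to $H(k)$. We find that $a\xi\in O[v_n^{-1}]e$. Since $e$ is part of a basis of $J$ and $a\ne0$, it follows that $\xi\in Oe$. Hence $\epsilon(e)$ is a unit of $O$. But $\epsilon(e)$ has degree $p^n-1$, so it maps to zero under the ring homomorphism $O\to K(n+1)_*$. This is the desired contradiction.
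\end{proof}

\appendix
\section{From cobordism modules to spectra}\label{app}
In this appendix we transport the main step in the smash product theorem of Hopkins and Ravenel to motivic spectra.

Let $\mathcal M^{\le n}$ be the moduli stack of $p$-local formal groups of height at most $n$. We use the following result \cite[\S\S8.3--8.5]{Rav}. There are integers $N,d$ and an idempotent of $\Z_{(p)}[\Sigma_d]$, cutting out a nonzero summand $Z^{\mathrm{top}}$ of $(\Sigma^\infty\CC\PP^N)^{\wedge d}_{(p)}$, such that for each $0\le h\le n$ we have
\[ \mathrm{Ext}^{s}_{\MU_*\MU}\bigl(\MU_*,\,v_h^{-1}\MU_*(Z^{\mathrm{top}})/I_h\bigr)=0\qquad\text{for }s\gg0. \]
Let $\mathcal V$ be the vector bundle on $\mathcal M^{\le n}$ defined by $\MU_*Z^{\mathrm{top}}$. Then there is an $s_0$ such that
\begin{equation}\label{eq:HR}
H^s(\mathcal M^{\le n},\mathcal V\otimes\mathcal F)=0\quad\text{for all $s>s_0$ and all quasi-coherent $\mathcal F$.}
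\end{equation}
Indeed, filtered colimits and the Landweber filtration theorem reduce this to $\mathcal F=\mathcal O/I_h$. That case follows by descending induction on $h$, using the exact sequence $0\to\mathcal O/I_h\to v_h^{-1}\mathcal O/I_h\to\mathcal O/(I_h,v_h^\infty)\to0$.

\begin{proposition}\label{prop:nilpotent}
For every $T\in\Sch$ there is a dualizable object $Z\in\SH_n(T)$ such that $Z\otimes(-)$ is conservative, and $Z$ lies in the thick subcategory generated by the objects underlying $\cD(T)$.
\end{proposition}
\begin{proof}
Let $Z$ be the summand of $(\Sigma^\infty\PP^N)^{\wedge d}_{(p)}$ in $\SH(S_0)_{(p)}$ cut out by the same idempotent. It is dualizable. The module $\MGL\wedge Z$ is a nonzero finite sum of twists of $\MGL_{(p)}$, with the same comodule structure as $\MU_*Z^{\mathrm{top}}$. So tensoring with $Z$ is conservative on each $\SH_n(T)$. It remains to show that, over $S_0$, $Z$ is $E$-equivalent to an object of the thick subcategory generated by $E$-modules.

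Let $G$ be the fiber of $\one\to E$, and consider the Adams tower $X_s=Z\wedge G^{\wedge s}$. Let $Y\in\SH(S_0)$ be compact. For each $c$, the group $\bigoplus_j[\Sigma^{2j+c,j}Y,\MGL_{(p)}]$ is a comodule over $\MU_*\MU$ \cite{NSO}, so it defines a quasi-coherent sheaf $\mathcal F$. The corresponding part of the cosimplicial group $[\Sigma^{*,*}Y,Z\wedge E^{\wedge(\bullet+1)}]$ is the Čech complex of $\mathcal V\otimes\mathcal F$ for the flat cover of $\mathcal M^{\le n}$ given by $L_{(p)}[v_n^{-1}]$. By \eqref{eq:HR}, the spectral sequence obtained by mapping $Y$ into the tower has $E_2^s=0$ for $s>s_0$.

Put $X_\infty=\lim X_s$ and $X'_s=X_s/X_\infty$. Fix $s\ge s_0$. The tower $(X'_t)_{t\ge s}$ has limit zero, so its spectral sequence converges conditionally. Its $E_2$-page is concentrated in filtration $s$, so it converges strongly \cite[Theorem 7.1]{Boa}. Hence $X'_{s+1}\to X'_s$ vanishes on every compact $Y$, i.e.\ it is a phantom map.

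The category $\SH(S_0)$ satisfies Brown representability for homology theories \cite{NS}, so the composite of two phantom maps is zero \cite[\S4.2]{HPS}. Thus $X'_{s+2}\to X'_s$ is zero for all $s\ge s_0$. It follows that $X'_0$ is a retract of $X_0/X_{s_0+2}$, which is a finite extension of $E$-modules.

Finally, the towers $E\wedge X_s$ and $E\wedge X'_s$ are both pro-zero. So $E\wedge X_\infty=0$, and $Z\to X'_0$ is an $E$-equivalence.
\end{proof}

\end{document}
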